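\documentclass[12pt]{article}
\usepackage{fullpage,amsmath,amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{defn}[thm]{Definition}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{rema}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\pf}{{\it Proof.}\hspace{2ex}}
\newcommand{\epfv}{\hspace*{\fill}\mbox{\rule{1ex}{1.4ex}}\vspace{1em}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\h}{\mathfrak{h}}
\newcommand{\kk}{\mathfrak{k}}
\newcommand{\CC}{\mathcal{C}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\GG}{\mathcal{G}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\Y}{\mathcal{Y}}
\newcommand{\K}{\mathsf{K}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\iHom}{\underline{\mathrm{Hom}}}
\newcommand{\iEnd}{\underline{\mathrm{End}}}
\newcommand{\Tr}{\mathrm{Tr}}
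\newcommand{\tr}{\mathrm{tr}}
\newcommand{\ch}{\mathrm{ch}}
\newcommand{\Ad}{\mathrm{Ad}}
\newcommand{\bP}{\overline{P}}

\title{{\bf A Kazhdan--Lusztig equivalence for twisted modules
for affine vertex operator algebras}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We extend the Kazhdan--Lusztig equivalence to twisted modules, for every simple Lie
algebra, every automorphism of finite order and every irrational level. Categories of
lower-bounded and grading-restricted twisted modules, with the action of untwisted
modules given by twisted intertwining operators, are equivalent to categories of
equivariant modules for quotients of a twisted reflection equation algebra. For an
involution, the grading-restricted twisted modules integrable over the fixed-point
group correspond to modules for the coideal subalgebra of the quantum symmetric pair,
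and monodromy corresponds to the universal $K$-matrix. This gives, for every $q$ which
is not a root of unity, the equivalence of linear module categories between the
cyclotomic Knizhnik--Zamolodchikov and coideal constructions conjectured by De Commer,
Neshveyev, Tuset and Yamashita.
\end{abstract}

\section{Introduction}

In \cite{H1}, Huang constructed the universal lower-bounded and grading-restricted
generalized twisted modules for an affine vertex operator algebra and identified them
with induced modules. His aim was to prepare for the study of twisted intertwining
operators. In this paper we determine, at irrational level, the twisted intertwining
operators by which untwisted modules act on twisted ones. We describe their operator
product expansion and their monodromy in terms of the quantum group.

Let $\g$ be a simple Lie algebra, $M(\ell,0)$ the universal affine vertex operator
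algebra of level $\ell\in\C\setminus\Q$, and $\kappa=\ell+h^{\vee}$. By the theorem of
Kazhdan and Lusztig \cite{KL} (see \cite{NT1} for all types), the grading-restricted
$M(\ell,0)$-modules of finite length form a braided tensor category $\CC$ equivalent to
the category of finite-dimensional $U_{q}(\g)$-modules of type $1$. Here
$q=e^{\pi i/r^{\vee}\kappa}$ and $r^{\vee}$ is the lacing number. For an automorphism
$g$ of finite order, the $g$-twisted modules give module categories over $\CC$. Since
$g$ need not act on $U_{q}(\g)$ with a fixed-point algebra quantizing $\g^{g}$, it is
not evident what these categories should be on the quantum side.

We show that they are governed by a single algebra $\F$, the reflection equation algebra
twisted by the diagram automorphism in the outer class of $g$. Moving an untwisted
module around a twisted module $W$ gives a homomorphism from $\F$ to the algebra of all
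twisted intertwining operators from $W$ to itself. For $W$ induced from a Verma module
for $\g^{g}$ with nonresonant dominant highest weight, or from its irreducible quotient,
we prove that this homomorphism is surjective and find its kernel (Theorem \ref{surj}).
It follows that the lower-bounded twisted modules induced from category $\OO$ for
$\g^{g}$ correspond to the equivariant $\F$-modules with an explicit central character.
The grading-restricted ones correspond to those killed by the unique maximal ideal with
this central character (Theorem \ref{main}).

When $g$ is an involution, $U(\g^{g})$ is quantized by Letzter's coideal subalgebra
$B\subset U_{q}(\g)$ \cite{Le}. We prove that the grading-restricted twisted modules
integrable over the fixed-point group correspond to the $B$-modules occurring in
finite-dimensional $U_{q}(\g)$-modules. Monodromy corresponds to the universal
$K$-matrix of Bao--Wang and Balagovi\'c--Kolb \cite{BW}, \cite{BK} (Theorem
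\ref{sym}). As consequences, for every $q$ which is not a root of unity, we obtain
complete reducibility and the classical branching rules for $B$, and a Kohno--Drinfeld
theorem for the braid groups of type B.

The closest earlier results concern the cyclotomic Knizhnik--Zamolodchikov (KZ)
equations, whose associators were studied by Enriquez \cite{E}. De Commer, Neshveyev,
Tuset and Yamashita \cite{DNTY1} attached three module $C^{*}$-categories to an
involution and $0<q<1$, conjectured that they are equivalent, and proved this for
$\mathfrak{sl}_{2}$. The first two come from the cyclotomic KZ equations and from $B$.
In \cite{DNTY2} they compared these two for all types when $\kappa^{-1}$ is a formal
variable. Brochier \cite{Br} treated inner automorphisms with abelian $\g^{g}$, also
formally. Theorem \ref{sym} gives the equivalence of the first two categories at every
irrational $\kappa$; we do not discuss $C^{*}$-structures or the third category.
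Quantum conjugacy classes and their vector bundles were studied, in the untwisted case,
by Mudrov \cite{M}. Other extensions of \cite{KL}, all for untwisted modules, are in
\cite{CF}, \cite{CDN} and \cite{CMY}. For general vertex operator algebras, differential
equations for twisted intertwining operators were derived by Tan \cite{T}. Crossed
tensor categories of twisted modules were recently constructed in \cite{X} and
\cite{R}, under a $C_{2}$-cofiniteness assumption which $M(\ell,0)$ does not satisfy.

The main difficulty is that a deformation from $\kappa=\infty$ proves surjectivity only
outside an unknown countable set of levels. To reach every irrational level, we compute
the determinant of an invariant pairing on $\F$. The quantum group shows that the
determinant is nonzero and bounds its degree, and the lower-bounded twisted modules
supply all of its zeros. This strategy is modeled on the determinants of Parthasarathy,
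Ranga Rao and Varadarajan \cite{PRV} and of Joseph and Letzter \cite{JL}. The basis we
use follows Baumann \cite{Ba} and Xiao and Zhu \cite{XZ}, and the last step follows
Bernstein and Gelfand \cite{BG}. We prove nothing at rational levels, and in particular
nothing about the integrable quotient $L(\ell,0)$. When $\g^{g}$ has a center, we also
exclude a countable family of hyperplanes of weights; it contains no rational weight.

In Section 2, we construct the module categories of twisted modules. In Section 3, we
study the algebra $\F$. In Section 4, we compute the central characters and the
determinant and prove the equivalence. Section 5 treats involutions.

\section{Twisted modules and twisted intertwining operators}

Fix a Cartan subalgebra $\h$, a Borel subalgebra $\mathfrak{b}\supset\h$ and Chevalley
generators of $\g$. Identify $\h$ with $\h^{*}$ by the invariant form for which long
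roots have square length $2$. Let $G$ be the simply connected group, $T$ its maximal
torus, $P\supset Q$ the weight and root lattices and $\rho$ the half sum of the positive
roots. For $\nu\in P_{+}$, let $X_{\nu}$ be the irreducible module with highest weight
vector $v_{\nu}$. Throughout, $\kappa\notin\Q$.

Every object of $\CC$ is induced from its lowest weight space $X$, a finite-dimensional
$\g$-module, and we denote it by $X$ too. The tensor product is then $X\otimes Y$, with
the KZ associator. We write $c$ for the braiding and $\theta_{X}=e^{2\pi iL_{X}}$ for
the twist, where $L_{X}$ is the action of $L(0)$ on $X$. On $X_{\nu}$ it is the scalar
$\Delta_{\nu}=(|\nu+\rho|^{2}-|\rho|^{2})/2\kappa$. The quantum dimension of $X$ is
$\Tr_{X}e^{2\pi i\rho/\kappa}$. We omit associators from formulas.

Let $\mu$ be a diagram automorphism, $\h_{0}=\h^{\mu}$ and $T_{0}=T^{\mu}$. Since $\mu$
permutes the simple coroots, $T_{0}$ is a torus. Its character lattice
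$\bP=P/(1-\mu)P$ is the restriction of $P$ to $\h_{0}$. We write $V[\beta]$ for the
$\h_{0}$-weight spaces of a module $V$. Let $\mu X$ be the space $X$ on which $a\in\g$
acts as $\mu^{-1}(a)$. This defines a braided autoequivalence $\mu$ of $\CC$.

Every automorphism of finite order is conjugate to one of the form
$$g=\Ad(s)\mu,\qquad s\in T_{0}\ \mbox{of finite order}.$$
Let $N$ be the order of $g$ and $\kk=\g^{g}$. The group $G^{g}$ is connected and
reductive \cite{S}, with maximal torus $T_{0}$. We use the Borel subalgebra
$\mathfrak{b}\cap\kk$ and the corresponding $\rho_{\kk}$ and Weyl group $W_{\kk}$. For
$m\in\frac{1}{N}\Z$, let $\g^{[m]}$ be the eigenspace of $g$ with eigenvalue
$e^{2\pi im}$.

For a $\kk$-module $M$ on which the center of $U(\kk)$ acts through a finite-dimensional
quotient, put
$$\widetilde{M}=U(\hat{\g}^{[g]})\otimes_{U(\hat{\g}^{[g]}_{+}\oplus\hat{\g}^{[g]}_{0})}M,$$
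where the twisted affine Lie algebra $\hat{\g}^{[g]}$ acts with level $\ell$. By Section
4 of \cite{H1}, this is a lower-bounded generalized $g$-twisted $M(\ell,0)$-module, and
it is grading restricted if $\dim M<\infty$. Let $a^{i}\in\g^{[\alpha^{i}]}$,
$0\le\alpha^{i}<1$, be a basis of $\g$ and $a^{i'}$ the dual basis. By Proposition 4.8
of \cite{H1}, $L(0)$ acts on $M$ as
$$L_{M}=\frac{1}{2\kappa}(C_{\kk}+\zeta)+\mbox{const},\qquad
\zeta=\sum_{i}\alpha^{i}[a^{i'},a^{i}],$$
where $C_{\kk}$ is the Casimir element. The element $\zeta$ is rational and central in
$\kk$, and it is $0$ if $g^{2}=1$. Put $\rho_{g}=\rho_{\kk}+\zeta/2$. On a module of
highest weight $\lambda$, the operator $L_{M}$ is the scalar
$$\Delta(\lambda)=\frac{|\lambda+\rho_{g}|^{2}}{2\kappa}+\mbox{const}.$$
Here and below, $|y|^{2}$ means $(y,y)$.

\begin{defn}
{\rm A weight $\lambda\in\h_{0}^{*}$ is {\it nonresonant} if
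$(\lambda,\beta)\notin\Q+\kappa\Q^{\times}$ for all $\beta\in\bP$. It is {\it dominant}
if $\langle\lambda+\rho_{\kk},\alpha^{\vee}\rangle$ is not a negative integer for any
positive root $\alpha$ of $\kk$, and {\it regular} if none of these numbers is $0$.}
\end{defn}

Rational weights are nonresonant. If $\lambda$ is nonresonant, then
\begin{equation}\label{nonres}
\Delta(\lambda')-\Delta(\lambda'')\notin\Q^{\times}\qquad
\mbox{for }\lambda',\lambda''\in\lambda+\bP.
\end{equation}
Let $\OO_{\lambda}$ be the part of the BGG category $\OO$ for $\kk$ with weights in
$\lambda+\bP$. Let $M_{\lambda}$ be the Verma module and $E_{\lambda}$ its irreducible
quotient. We shall study two categories of twisted modules. The first,
$\OO_{\lambda}^{[g]}$, consists of the lower-bounded modules $\widetilde{M}$ with
$M\in\OO_{\lambda}$. The second, $\GG_{\lambda}^{[g]}$, consists of all
grading-restricted generalized $g$-twisted modules of finite length on which $\h_{0}$
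acts semisimply with weights in $\lambda+\bP$.

Thus $\GG_{0}^{[g]}$ consists of the modules integrable over $G^{g}$, and
$\GG_{0}^{[1]}=\CC$. If $\kk$ is semisimple, every grading-restricted generalized
$g$-twisted module of finite length is a direct sum of objects of categories
$\GG_{\lambda}^{[g]}$ with $\lambda$ rational.

In the rest of this section $\lambda$ is nonresonant. The arguments adapt those of
\cite{TK}, \cite{KL} and \cite{E}.

\begin{prop}\label{ind}
The functor $M\mapsto\widetilde{M}$ is an equivalence from $\OO_{\lambda}$ to
$\OO_{\lambda}^{[g]}$. It identifies the finite-dimensional modules with
$\GG_{\lambda}^{[g]}$, which is therefore semisimple. The contragredient of
$\widetilde{M}$, graded by conformal weight and $\h_{0}$-weight, is induced from the
graded dual of $M$.
\end{prop}
\pf
The subspace of $\widetilde{M}$ of degree $j\in\frac{1}{N}\Z$ belongs to
$\OO_{\lambda}$. The eigenvalues of $L(0)$ on it have the form $\Delta(\lambda')+j$. On
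vectors killed by $\hat{\g}^{[g]}_{+}$ they also have the form $\Delta(\lambda'')$. By
(\ref{nonres}), all such vectors lie in $M$. Hence the functor is fully faithful and
preserves irreducibility. It also follows that the contragredient is generated by its
part of degree $0$. It is then induced, since it has the character of the induced
module.

Let $W\in\GG_{\lambda}^{[g]}$ be indecomposable. The lowest weights of its composition
factors are congruent modulo $\frac{1}{N}\Z$, so they are equal by (\ref{nonres}). Thus
$W$ is a quotient of $\widetilde{M}$, where $M$ is its lowest weight space. The kernel
does not meet $M$ and hence is $0$.
\epfv

We use twisted intertwining operators as in \cite{H2}, allowing logarithms. The module
inserted at the variable point is always untwisted.

\begin{prop}\label{intertw}
For $X\in\CC$ and $M_{1},M_{2}\in\OO_{\lambda}$, taking the component in degree $0$
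identifies the space of twisted intertwining operators of type
$\binom{\widetilde{M}_{2}}{X\;\widetilde{M}_{1}}$ with
$\Hom_{\kk}(X\otimes M_{1},M_{2})$.
\end{prop}
\pf
Let $\mathfrak{a}$ be the Lie algebra spanned by the functions
$a\otimes x^{m}(x-1)^{-k}$, for $a\in\g^{[m]}$ and $k\ge0$. The Jacobi identity for the
generating fields says that $\langle w_{2}',\Y(w,1)w_{1}\rangle$ is invariant under
$\mathfrak{a}$, acting through its expansions at $\infty$, $1$ and $0$. By partial
fractions, any prescribed terms of negative order at these three points are those of an
element of $\mathfrak{a}$, which is unique modulo $\kk$. All three modules are induced,
by Proposition \ref{ind}. So restriction to degree $0$ is a bijection from
$\mathfrak{a}$-invariant functionals to $\kk$-invariant functionals.

An invariant functional determines $\Y(w,z)$ by conjugation with $z^{L(0)}$. The Jacobi
identity for the generating fields implies the one for all of $M(\ell,0)$. The
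resulting commutator formula for $L(0)$ gives the $L(-1)$-derivative property.
\epfv

Thus the fusion product of $X$ and $\widetilde{M}$ is induced from $X\otimes M$. From
now on we often write $M$ for $\widetilde{M}$ and $X\boxtimes M$ for this fusion product.
The map $s:X\to\mu X$ is $\kk$-linear, so we have natural isomorphisms
\begin{equation}\label{Kdef}
\K_{X,M}=(s\otimes1)\,e^{2\pi i(L_{X\otimes M}-L_{M}-L_{X})}:
X\boxtimes M\to\mu X\boxtimes M.
\end{equation}
They describe the substitution $z\mapsto e^{2\pi i}z$ in a twisted intertwining
operator.

\begin{prop}\label{modcat}
Products and iterates of twisted intertwining operators converge and are associative.
They make $\OO_{\lambda}^{[g]}$ and $\GG_{\lambda}^{[g]}$ module categories over $\CC$,
and
\begin{align}
\K_{X,Y\boxtimes M}&=c_{Y,\mu X}\,(1_{Y}\boxtimes\K_{X,M})\,c_{X,Y},\label{K1}\\
\K_{X\otimes Y,M}&=c_{\mu X,\mu Y}^{-1}\,(1_{\mu Y}\boxtimes\K_{X,M})\,c_{X,\mu Y}\,
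(1_{X}\boxtimes\K_{Y,M}).\label{K2}
\end{align}
\end{prop}
\pf
As in Proposition \ref{intertw}, all matrix coefficients of a product or iterate are
obtained from its component $\Upsilon$ in degree $0$, by formulas rational in the
$z_{i}^{1/N}$ which do not depend on the bracketing. Here $\Upsilon$ is a $\kk$-linear
map on $X_{1}\otimes\cdots\otimes X_{k}\otimes M$. Let $\Omega^{(m)}$ be the component
of the Casimir tensor in $\g^{[m]}\otimes\g^{[-m]}$. The Sugawara formula and the Jacobi
identity give
\begin{equation}\label{KZ}
z_{i}\frac{\partial\Upsilon}{\partial z_{i}}=\Upsilon\circ\Bigl(L_{X_{i}\otimes M}-L_{M}-L_{X_{i}}
-\frac{1}{\kappa}\sum_{j\ne i}\sum_{m>0}(z_{i}/z_{j})^{m}\,\Omega^{(m)}_{ij}\Bigr),
\end{equation}
where the geometric series over $m\in\frac{1}{N}\Z$ stand for their sums. In the
variables $z_{i}^{1/N}$ these are the cyclotomic KZ equations. They have regular
singularities, which gives convergence.

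Take $k=2$. By nonresonance, no two exponents at $z_{2}=0$, or at $z_{1}=z_{2}$, differ
by a nonzero rational number. The product and the iterate of the universal intertwining
operators are therefore the fundamental solutions normalized at these two points. The
connection matrix between them is a natural $\kk$-automorphism of
$X_{1}\otimes X_{2}\otimes M$, and it is the associativity isomorphism. For $k=3$, the
five bracketings give fundamental solutions on the simply connected region
$z_{1}>z_{2}>z_{3}>0$. Their ratios are the five associativity isomorphisms, so the
pentagon identity holds.

When $z_{1}$ goes once around $0$, the coefficients of (\ref{KZ}) are conjugated by $g$
in the first factor. Applying $s$ returns us to (\ref{KZ}) with $\mu X_{1}$ in place of
$X_{1}$. A loop of $z_{1}$ around both $z_{2}$ and $0$ is a half turn around $z_{2}$,
followed by a loop around $0$ and another half turn. This is (\ref{K1}). Finally,
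(\ref{Kdef}) and the invariance of $\Omega^{(m)}$ under $g\otimes g$ give
$$c_{\mu Y,\mu X}c_{\mu X,\mu Y}\K_{X\otimes Y,M}
=\K_{X,\mu Y\boxtimes M}(1\boxtimes\K_{Y,M}).$$
Together with (\ref{K1}), this proves (\ref{K2}).
\epfv

\begin{rema}\label{holo}
{\rm On a fixed weight space of $X\otimes Y\otimes M_{\lambda}$, trivialized by a PBW
basis, (\ref{KZ}) is a finite system with coefficients polynomial in
$(\kappa^{-1},\lambda)$. Its connection matrix is therefore meromorphic on
$\C\times\h_{0}^{*}$. It is holomorphic near $\kappa^{-1}=0$, and near every point with
$\kappa$ irrational and $\lambda$ nonresonant. It equals $1$ at $\kappa^{-1}=0$, and its
Taylor coefficients in $\kappa^{-1}$ are polynomials in $\lambda$.}
\end{rema}

For twisted modules $M_{1},M_{2}$, define an ind-object $\iHom(M_{1},M_{2})$ of $\CC$ by
$$\Hom_{\CC}(V,\iHom(M_{1},M_{2}))=\Hom(V\boxtimes M_{1},M_{2}).$$
Its multiplicity spaces are the spaces of twisted intertwining operators. The operator
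product expansion makes $\iEnd(M)=\iHom(M,M)$ an algebra and $\iHom(M,M_{2})$ a right
module for it.

\section{The twisted reflection equation algebra}

The automorphism $\mu$ also acts on $U_{q}(\g)$. For $\eta\in P_{+}^{\mu}$, let
$\mu_{\eta}:\mu X_{\eta}\to X_{\eta}$ be the isomorphism fixing $v_{\eta}$, for $\g$ or
for $U_{q}(\g)$. The twisted character
$$\ch_{\eta}(t)=\Tr_{X_{\eta}}(\mu_{\eta}t),\qquad t\in T_{0},$$
belongs to $\C[P^{\mu}]$. It does not depend on $q$, because $\mu_{\eta}$ permutes the
canonical basis.

\begin{lemma}\label{compat}
The Kazhdan--Lusztig equivalence intertwines the two functors $\mu$, by a monoidal
isomorphism which matches the maps $\mu_{\eta}$.
\end{lemma}
\pf
By \cite{NT2}, the monoidal autoequivalences of the category of $U_{q}(\g)$-modules
which fix all isomorphism classes are classified by $H^{2}(P/Q,\C^{\times})$. A braided
one has a symmetric cocycle and so is trivial. Hence the two functors are monoidally
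isomorphic. The two families $\mu_{\eta}$ then differ by scalars $e(\eta)$. The
inclusions $X_{\eta+\eta'}\subset X_{\eta}\otimes X_{\eta'}$ show that $e$ is a
character of $P^{\mu}$.

Let $\beta$ be the sum of a $\mu$-orbit of simple roots. The space
$\Hom(X_{2\rho-\beta},X_{\rho}\otimes X_{\rho})$ has dimension $1$, unless the orbit
consists of two adjacent roots. In that case it has dimension $2$ and the braiding has
opposite eigenvalues on it. On each eigenline of the braiding, $\mu$ acts by a root of
unity, which by continuity in $q$ is the classical one. So $e(\beta)=1$. Thus $e$ is a
character of $P^{\mu}/Q^{\mu}$. Extend it to $P/Q$ and use the extension to correct the
monoidal isomorphism.
\epfv

Everything in this section can therefore be read either in $\CC$ or for $U_{q}(\g)$.
Put
$$\F=\coprod_{\nu\in P_{+}}(\mu X_{\nu})^{*}\otimes X_{\nu},\qquad
\F[V]=\Hom_{\CC}(V,\F)=\coprod_{\nu\in P_{+}}\Hom(\mu X_{\nu}\otimes V,X_{\nu}).$$
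For reducible $X$, a morphism $\mu X\otimes V\to X$ represents the element of $\F[V]$
which is the sum of its diagonal blocks. This element is unchanged by conjugation with
an isomorphism $X\to X'$. The product of $\Phi:\mu X\otimes V\to X$ and
$\Phi':\mu Y\otimes V'\to Y$ is represented by
$$\Phi\Phi'=(\Phi\otimes\Phi')(1\otimes c_{V,\mu Y}^{-1}\otimes1):
\mu(X\otimes Y)\otimes V\otimes V'\to X\otimes Y.$$
This makes $\F$ an algebra, the {\it $\mu$-twisted reflection equation algebra} (see
\cite{BBJ} and \cite{KM}). Ideals and modules for $\F$ are always taken among
ind-objects of $\CC$, that is, they are $U_{q}(\g)$-equivariant.

Conjugation with the braiding shows that $Z=\F[\C]$ is central. It has the basis
$z_{\eta}$, $\eta\in P_{+}^{\mu}$, represented by the maps $\mu_{\eta}$. We identify $Z$
with an algebra of functions on $T_{0}$ by $z_{\eta}\mapsto\ch_{\eta}$. Composing the
product with the coevaluation $\C\to V\otimes V^{*}$ gives a $Z$-bilinear pairing
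$$\langle\cdot,\cdot\rangle:\F[V]\times\F[V^{*}]\to Z.$$

\begin{lemma}\label{symm}
We have $\langle\Phi,\Phi'\rangle=\langle\Phi',\Phi\rangle$, where $V^{**}$ is
identified with $V$ by the ribbon structure.
\end{lemma}
\pf
We may take $X$, $Y$ and $V$ irreducible. Conjugating $\Phi\Phi'$ by $c_{X,Y}$ gives
$$(\Phi'\otimes\Phi)(1\otimes c_{\mu X,V^{*}}\otimes1)(1\otimes1\otimes c_{V,V^{*}}).$$
The factor $c_{V,V^{*}}$ turns the coevaluation of $V$ into $\theta_{V}^{-1}$ times
that of $V^{*}$. To obtain $\Phi'\Phi$, we must also reverse the remaining crossing.
After composing with the coevaluation, this replaces $\Phi$ by
$\Phi c_{V,\mu X}c_{\mu X,V}=\theta_{X}\theta_{\mu X}^{-1}\theta_{V}^{-1}\Phi
=\theta_{V}^{-1}\Phi$. So the same factor occurs on both sides.
\epfv

\begin{prop}\label{action}
Let $M$ be an object of a module category over $\CC$, with isomorphisms
$\K_{X,M}:X\boxtimes M\to\mu X\boxtimes M$ natural in $X$ and satisfying
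{\rm(\ref{K2})}. For $\Phi:\mu X\otimes V\to X$, let $a_{\Phi}:V\boxtimes M\to M$ be the
partial quantum trace over $\mu X$ of $\K_{X,M}(\Phi\boxtimes1)$. Then
$\Phi\mapsto a_{\Phi}$ defines an algebra homomorphism $\F\to\iEnd(M)$.
\end{prop}
\pf
By naturality, $a_{\Phi}$ depends only on the class of $\Phi$. Substitute (\ref{K2}) in
the definition of $a_{\Phi\Phi'}$. At all three crossings, the strand labeled $\mu Y$
passes under the strand labeled $X$, $\mu X$ or $V$. Its closure can therefore be slid
off these strands. This gives $a_{\Phi\Phi'}=a_{\Phi}(1_{V}\boxtimes a_{\Phi'})$.
\epfv

In the next two propositions we also allow $q=1$, meaning the symmetric category of
$\g$-modules. For $\Phi:\mu X_{\nu}\otimes V\to X_{\nu}$, define a functional $[\Phi]$
on the $\h$-weight space $V_{\nu-\mu\nu}$ by
$$\Phi(v_{\nu}\otimes u)=[\Phi](u)\,v_{\nu}.$$
By the usual description of tensor product multiplicities \cite{PRV}, the map
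$\Phi\mapsto[\Phi]$ is a bijection onto the functionals vanishing on all the subspaces
$F_{i}^{\langle\mu\nu,\alpha_{i}^{\vee}\rangle+1}V$. The canonical basis of $V$ has the
property that $F_{i}^{n}V$ is spanned by the elements $b$ with $\varepsilon_{i}(b)\ge n$
\cite{Ka}. So these functionals have as a basis the dual vectors $b^{*}$ such that
\begin{equation}\label{cond}
\mathrm{wt}\,b=\nu-\mu\nu,\qquad
\varepsilon_{i}(b)\le\langle\mu\nu,\alpha_{i}^{\vee}\rangle\quad\mbox{for all }i.
\end{equation}
The first equation has a solution exactly when $b\in V[0]$. Considering each $\mu$-orbit
of indices separately, we see that the solutions $\nu$ of (\ref{cond}) then form a set
$\nu_{b}+P_{+}^{\mu}$. The weight $\nu_{b}$ does not depend on $q$. Let $\Phi_{b}$ be
the morphism with $\nu=\nu_{b}$ and $[\Phi_{b}]=b^{*}$. Define $\nu_{b'}$ and
$\Phi_{b'}$ for $V^{*}$ in the same way, and put
$$D_{q}=\det\bigl(\langle\Phi_{b},\Phi_{b'}\rangle\bigr)\in Z,\qquad
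\Sigma=\sum_{b}\nu_{b}+\sum_{b'}\nu_{b'}.$$

\begin{prop}\label{basis}
The $\dim V[0]$ elements $\Phi_{b}$ form a basis of $\F[V]$ over $Z$, and $D_{q}\ne0$.
\end{prop}
\pf
Order $P$ by a generic real linear function which is positive on the simple roots. The
highest component of $z_{\eta}\Phi_{b}$ has index $\nu_{b}+\eta$ and functional $b^{*}$.
By (\ref{cond}), these highest components form a basis of $\F[V]$ over $\C$. Hence so do
the elements $z_{\eta}\Phi_{b}$.

It remains to show that a nonzero element of $\F[V]$ cannot be orthogonal to
$\F[V^{*}]$. Let $\Phi$ be its highest component, of index $\nu$, and choose $u$ with
$[\Phi](u)\ne0$. Put $\nu'=n\rho-\nu$, so that $\mu\nu'-\nu'=\nu-\mu\nu$. For large $n$
there is a morphism $\Psi:\mu X_{\nu'}\to V\otimes X_{\nu'}$ with
$$\Psi(v_{\nu'})=u\otimes v_{\nu'}+\mbox{terms of lower weight in }X_{\nu'}.$$
By duality and the braiding, $\Psi$ corresponds to an element $\Phi'\in\F[V^{*}]$ such
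that $\langle\Phi,\Phi'\rangle$ is represented by $(\Phi\otimes1)(1\otimes\Psi)$. This
morphism sends $v_{\nu}\otimes v_{\nu'}$ to $[\Phi](u)\,v_{\nu}\otimes v_{\nu'}$. So the
coefficient of $z_{n\rho}$ in $\langle\Phi,\Phi'\rangle$ is $[\Phi](u)\ne0$. Components
of index lower than $\nu$ do not contribute to this coefficient.
\epfv

The elements $t\in T_{0}$ for which the fixed-point algebra of $\Ad(t)\mu$ is larger
than $\h_{0}$ form a finite union of torsion cosets of subtori of codimension $1$. Let
$\mathcal{H}$ be the set of these cosets. If $t\in H\in\mathcal{H}$ lies on no other
member of $\mathcal{H}$, the fixed-point algebra has exactly two roots $\pm\alpha_{H}$,
and $H=t\exp(\alpha_{H}^{\perp})$. The following determinant was computed by Xiao and
Zhu \cite{XZ}. We give a proof in the form that we need.

\begin{prop}\label{classical}
The monomial $t^{\Sigma}$ occurs in $D_{1}$, and the divisor of $D_{1}$ on $T_{0}$ is
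$$\sum_{H\in\mathcal{H}}\ \sum_{n\in\Z\setminus\{0\}}\dim V[n\alpha_{H}]\cdot H.$$
\end{prop}
\pf
For $q=1$, associate to $\Phi$ the map from $G$ to $V^{*}$ whose value at $x$ is
$u\mapsto\Tr(x\,\Phi(\cdot\otimes u))$. By the Peter--Weyl theorem, this identifies
$\F[V]$ with the regular maps which are equivariant for twisted conjugation. On $T_{0}$
they take values in $V[0]^{*}$. Hence $D_{1}=R_{V}R_{V^{*}}$ up to a constant, where
$R_{V}(t)$ is the determinant of the vectors $\Phi_{b}(t)$. The highest term of
$\Phi_{b}(t)$ is $t^{\nu_{b}}b^{*}$, which proves the first statement.

Let $t\in T_{0}$, and let $\mathfrak{l}$ be the fixed-point algebra of $\Ad(t)\mu$. The
twisted conjugacy class of $t$ is closed. Its stabilizer is connected with Lie algebra
$\mathfrak{l}$, and its normal space is the adjoint module $\mathfrak{l}$. By Luna's
slice theorem \cite{Lu}, the completion of $\F[V]$ at $t$ is the completion at $0$ of
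$(\C[\mathfrak{l}]\otimes V^{*})^{\mathfrak{l}}$. If $\mathfrak{l}=\h_{0}$, this shows
$R_{V}(t)\ne0$.

Suppose that $t$ is a general point of $H$, so that
$[\mathfrak{l},\mathfrak{l}]=\mathfrak{sl}_{2}$. Then
$(\C[\mathfrak{l}]\otimes V^{*})^{\mathfrak{l}}$ is free over the invariants. It has one
generator of degree $j$ for each irreducible summand of $V^{*}$ of dimension $2j+1$ on
which the center of $\mathfrak{l}$ acts as $0$. On $\h_{0}$, this generator is
$\alpha_{H}^{j}$ times a vector of weight $0$. Thus $R_{V}$ vanishes along $H$ to order
$\sum j=\sum_{n>0}\dim V[n\alpha_{H}]$. The same holds for $R_{V^{*}}$.
\epfv

\section{The equivalence}

\subsection{Central characters of twisted modules}

For $\lambda\in\h_{0}^{*}$, put
$$t_{\lambda}=s\,e^{2\pi i(\lambda+\rho_{g})/\kappa}\in T_{0},$$
and let $\chi_{\lambda}:Z\to\C$ be evaluation at $t_{\lambda}$.

\begin{prop}\label{central}
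If $\lambda$ is nonresonant, then $Z$ acts on $\widetilde{M}_{\lambda}$ and
$\widetilde{E}_{\lambda}$ by $\chi_{\lambda}$.
\end{prop}
\pf
The element $z_{\eta}$ acts on $M_{\lambda}$ by a scalar $\omega_{\eta}(\lambda)$, and
by naturality it acts on $E_{\lambda}$ by the same scalar. The highest weights of the
irreducible $G^{g}$-modules are Zariski dense in $\h_{0}^{*}$. By Remark \ref{holo}, it
is therefore enough to prove $\omega_{\eta}(\lambda)=\ch_{\eta}(t_{\lambda})$ for these
$\lambda$ and for $\kappa$ outside a countable set. We work in $\GG_{0}^{[g]}$.

At $\kappa^{-1}=0$, the map $\F[V]\to\Hom(V\boxtimes E_{0},E_{0})=(V^{*})^{\kk}$
evaluates equivariant maps at $s$. It is surjective, since the twisted conjugacy class
of $s$ is closed and isomorphic to $G/G^{g}$. So for $\kappa$ outside a countable set it
is surjective for all $V$.

For an endomorphism $\phi$ of $V\boxtimes E_{0}$, let $\tr\,\phi\in\C$ be its partial
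quantum trace over $V$. By duality, morphisms $V\boxtimes E_{0}\to V'\boxtimes E_{0}$
come from $\F[V'^{*}\otimes V]$. Hence Lemma \ref{symm} gives
$\tr\,\phi\psi=\tr\,\psi\phi$ for all morphisms $\phi,\psi$ in opposite directions.
Every irreducible $G^{g}$-module occurs in some $V$. So $\tr$ extends to a trace on the
semisimple category $\GG_{0}^{[g]}$, compatible with partial traces. Put
$d(\lambda)=\tr\,1_{E_{\lambda}}$. This number tends to $\dim E_{\lambda}$ as
$\kappa\to\infty$, so we may assume that it is nonzero.

Extend $d$ to $\bP$ so that it is alternating for the $\rho_{\kk}$-shifted action of
$W_{\kk}$. Taking the trace of the identity of $X\boxtimes E_{\lambda}$ and using the
Brauer--Klimyk rule, we get
$$\sum_{\beta}\dim X[\beta]\;d(\lambda+\beta)=(\Tr_{X}e^{2\pi i\rho/\kappa})\,d(\lambda)
\qquad(\lambda\in\bP).$$
Regard $d$ as a functional on $\C[\bP]=\C[T_{0}]$. This equation says that $d$ factors
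through the intersection of $T_{0}$ with the fiber of $T\to T/W$ through
$e^{2\pi i\rho/\kappa}$, where $W$ is the Weyl group of $\g$. Since $\kappa\notin\Q$,
the fiber is a free orbit, hence reduced. Its points in $T_{0}$ are the
$e^{2\pi iy/\kappa}$ with $y\in W\rho\cap\h_{0}$. Therefore
$$d(\lambda)=\delta(t_{\lambda}),\qquad\mbox{where}\quad
\delta(t)=\sum_{y\in W\rho\cap\h_{0}}c_{y}t^{y}$$
for some constants $c_{y}$.

Write $\ch_{\eta}(t)=\sum m_{\beta}t^{\beta}$. Define an operator $\Gamma$ on
$\C[T_{0}]$ by
$$\Gamma t^{\gamma}=e^{\pi i(|\gamma|^{2}-|\eta+\rho|^{2})/\kappa}\,t^{\gamma}.$$
Apply the Brauer--Klimyk rule to the eigenspaces of the $\kk$-linear operator
$\mu_{\eta}s$ on $X_{\eta}$. Using (\ref{Kdef}) and $|y|^{2}=|\rho|^{2}$, we find
\begin{align*}
\omega_{\eta}(\lambda)d(\lambda)&=\tr(\mu_{\eta}\K_{X_{\eta},E_{\lambda}})\\
&=\sum_{\beta}m_{\beta}s^{\beta}
e^{2\pi i(\Delta(\lambda+\beta)-\Delta(\lambda)-\Delta_{\eta})}d(\lambda+\beta)
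=\Gamma(\ch_{\eta}\delta)(t_{\lambda}).
\end{align*}
We now compute the same number in a second way. By naturality,
$\K_{X^{*}\otimes X,M}$ fixes the coevaluation. By (\ref{K2}), the partial trace of
$\mu_{\eta}\K_{X_{\eta},M}$ is then equal to that of
$(\mu_{\eta}^{\vee}\K_{X_{\eta}^{*},M})^{-1}$, where $\mu_{\eta}^{\vee}$ is the
contragredient of $\mu_{\eta}$. Indeed, the two braidings in (\ref{K2}) contribute
opposite twists. Hence
$$\omega_{\eta}(\lambda)d(\lambda)=\sum_{\beta}m_{\beta}s^{\beta}
e^{-2\pi i(\Delta(\lambda-\beta)-\Delta(\lambda)-\Delta_{\eta})}d(\lambda-\beta)
=\Gamma^{-1}(\ch_{\eta}\delta)(t_{\lambda}).$$
The points $t_{\lambda}$ are Zariski dense in $T_{0}$, so $\Gamma^{2}$ fixes
$\ch_{\eta}\delta$. As $\kappa\notin\Q$, the number $-1$ is not an eigenvalue of
$\Gamma$. Thus $\Gamma$ fixes $\ch_{\eta}\delta$, and
$\omega_{\eta}(\lambda)=\ch_{\eta}(t_{\lambda})$.
\epfv

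\subsection{The determinant}

Fix $V$ and a nonresonant dominant weight $\lambda_{0}$. Every $\lambda$ close to
$\lambda_{0}$ is dominant, so $M_{\lambda}$ is projective in category $\OO$. The module
$V^{*}\otimes M_{\lambda'}$ has a Verma flag, and $E_{\lambda}$ is a composition factor
of no Verma module other than $M_{\lambda}$. Hence
\begin{equation}\label{dims}
\dim\Hom_{\kk}(V\otimes M_{\lambda},M_{\lambda'})
=[V^{*}\otimes M_{\lambda'}:E_{\lambda}]=\dim V[\lambda'-\lambda].
\end{equation}
In particular, the spaces $\Hom(V\boxtimes M_{\lambda},M_{\lambda})$ have constant
dimension $\dim V[0]$. They are the kernels of a holomorphic family of linear maps, so
they form a holomorphic vector bundle near $\lambda_{0}$. Trivialize this bundle and the
one for $V^{*}$.

Let $A(\lambda)$ and $A'(\lambda)$ be the square matrices whose columns are the
$a_{\Phi_{b}}$ and the $a_{\Phi_{b'}}$. Let $J(\lambda)$ be the matrix of the pairing
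$$(a,a')\mapsto a\,(1_{V}\boxtimes a')\,(\mathrm{coev}\boxtimes1)
\in\mathrm{End}\,M_{\lambda}=\C.$$
All three are holomorphic near $\lambda_{0}$, by Remark \ref{holo}. By Propositions
\ref{action} and \ref{central},
\begin{equation}\label{factor}
D_{q}(t_{\lambda})=\det A(\lambda)\,\det J(\lambda)\,\det A'(\lambda)
\end{equation}
for nonresonant $\lambda$, and by density for all $\lambda$ near $\lambda_{0}$.

\begin{lemma}\label{zeros}
Let $\alpha$ be a positive root of $\kk$ such that
$n=\langle\lambda_{0}+\rho_{\kk},\alpha^{\vee}\rangle$ is a positive integer. Then
$\det J$ vanishes to order at least $\dim V[n\alpha]$ along the hyperplane
$\lambda_{0}+\alpha^{\perp}$.
\end{lemma}
\pf
On this hyperplane, $M_{\lambda-n\alpha}$ is a proper submodule of $M_{\lambda}$. If $a$
takes values in it, then so does the scalar obtained by pairing $a$ with any $a'$. That
scalar must be $0$. By (\ref{dims}), the corank of $J$ is at least
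$\dim V[-n\alpha]=\dim V[n\alpha]$ at every point of the hyperplane near $\lambda_{0}$.
\epfv

For $H\in\mathcal{H}$ and $n\in\Z$, put $H_{n}=H\,e^{\pi in\alpha_{H}/\kappa}$. These
hypersurfaces are pairwise distinct, because the $H$ are torsion cosets and
$\kappa\notin\Q$.

\begin{thm}\label{det}
The divisor of $D_{q}$ on $T_{0}$ is
$\sum_{H\in\mathcal{H}}\sum_{n\ne0}\dim V[n\alpha_{H}]\cdot H_{n}$.
\end{thm}
\pf
The function $D_{q}$ depends on $\mu$ but not on $s$, so we are free to vary $s$. Given
$H$, choose $s\in H$ of finite order and on no other member of $\mathcal{H}$. Then $\kk$
has one positive root, which we may take to be $\alpha_{H}$. For $n>0$, choose a
rational $\lambda_{0}$ with $\langle\lambda_{0}+\rho_{\kk},\alpha_{H}^{\vee}\rangle=n$.
The local isomorphism $\lambda\mapsto t_{\lambda}$ maps
$\lambda_{0}+\alpha_{H}^{\perp}$ onto $H_{n}$. By (\ref{factor}) and Lemma \ref{zeros},
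$D_{q}$ vanishes along $H_{n}$ to order at least $\dim V[n\alpha_{H}]$. The reflection
in $W_{\kk}$ preserves the function $x\mapsto D_{q}(sx)$, so the same holds for
$H_{-n}$.

Thus $D_{q}$ is divisible by a product $\Pi$ of binomials having the stated divisor.
Choose a real linear function on $\bP$ which is injective and is positive on the
restrictions of the simple roots. Define the width of a nonzero Laurent polynomial as
the difference between the largest and the smallest value of this function on its
support. Width is additive under multiplication and unchanged by translation in $T_{0}$.
By Proposition \ref{classical}, $\Pi$ and $D_{1}$ have the same width.

The entry $\langle\Phi_{b},\Phi_{b'}\rangle$ is a combination of the $z_{\eta}$ with
$\eta\le\nu_{b}+\nu_{b'}$. So the support of $D_{q}$ lies between $w_{0}\Sigma$ and
$\Sigma$, where $w_{0}$ is the longest element of $W$. Both extremes occur in $D_{1}$,
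by Proposition \ref{classical} and the $w_{0}$-invariance of twisted characters. Since
$D_{q}\ne0$ by Proposition \ref{basis}, the quotient $D_{q}/\Pi$ has width $0$. It is
therefore a nonzero multiple of a monomial.
\epfv

\subsection{The main theorems}

Put $\F_{\lambda}=\F/(\ker\chi_{\lambda})\F$.

\begin{thm}\label{surj}
Let $\kappa\notin\Q$, and let $\lambda$ be nonresonant and dominant.
\begin{enumerate}
\item Monodromy gives an isomorphism of algebras
$\F_{\lambda}\to\iEnd(\widetilde{M}_{\lambda})$.
\item The algebra $\F$ has a unique maximal ideal $I_{\lambda}$ containing
$\ker\chi_{\lambda}$, and monodromy gives an isomorphism
$\F/I_{\lambda}\to\iEnd(\widetilde{E}_{\lambda})$.
\end{enumerate}
\end{thm}
\pf
Take $\lambda_{0}=\lambda$ in (\ref{factor}). Suppose that $t_{\lambda}\in H_{n}$ with
$n\ne0$, and put $\alpha=\alpha_{H}$. The character $\alpha$ takes roots of unity as
values at $s$ and on $H$. Hence
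$$(\lambda+\rho_{g}-n\alpha/2,\alpha)\in\kappa\Q.$$
By nonresonance this number is $0$. It follows that $s\in H$. So $\alpha$ is a root of
$\kk$ and $\langle\lambda+\rho_{\kk},\alpha^{\vee}\rangle=n$. Changing the signs of
$\alpha$ and $n$ if necessary, we may take $\alpha$ positive, and then $n>0$ by
dominance.

Thus every component of the divisor of the left side of (\ref{factor}) through $\lambda$
is one of the hyperplanes of Lemma \ref{zeros}. By that lemma and Theorem \ref{det},
$\det J$ already accounts for its full multiplicity. Therefore
$\det A(\lambda)\ne0$, that is, the $a_{\Phi_{b}}$ form a basis of
$\Hom(V\boxtimes M_{\lambda},M_{\lambda})$. This holds for every $V$, and Proposition
\ref{basis} gives the first statement.

Since $M_{\lambda}$ is projective, $\iEnd(M_{\lambda})\to\iHom(M_{\lambda},E_{\lambda})$
is surjective. By naturality of $\K$, the resulting surjection from $\F$ factors through
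the subobject $\iEnd(E_{\lambda})$. Hence $\F\to\iEnd(E_{\lambda})$ is surjective. Let
$I_{\lambda}$ be its kernel.

Let $I$ be an ideal containing $\ker\chi_{\lambda}$ and not contained in $I_{\lambda}$.
Then some $\Phi:V\to I$ acts nontrivially on $E_{\lambda}$, so
$a_{\Phi}:V\boxtimes M_{\lambda}\to M_{\lambda}$ is surjective. By projectivity it has a
right inverse. By duality and the first statement, this right inverse is
$(1\boxtimes a_{\Phi'})(\mathrm{coev}\boxtimes1)$ for some $\Phi'\in\F[V^{*}]$. Then
$\chi_{\lambda}(\langle\Phi,\Phi'\rangle)=1$, and so $I=\F$.
\epfv

Every class $\lambda+\bP$ contains a regular dominant weight. If
$\GG_{\lambda}^{[g]}\ne0$, it contains the highest weight of a finite-dimensional
module. So the next theorem covers every nonresonant class.

\begin{thm}\label{main}
Let $g=\Ad(s)\mu$ be an automorphism of finite order, let $\kappa\notin\Q$, and let
$\lambda$ be nonresonant, dominant and regular.
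\begin{enumerate}
\item The functor $\iHom(\widetilde{M}_{\lambda},\cdot)$ is an equivalence from
$\OO_{\lambda}^{[g]}$ to the category of finitely generated $U_{q}(\g)$-equivariant
right $\F_{\lambda}$-modules.
\item If $\dim E_{\lambda}<\infty$, it restricts to an equivalence from
$\GG_{\lambda}^{[g]}$ to the category of finitely generated $U_{q}(\g)$-equivariant
right $\F/I_{\lambda}$-modules.
\end{enumerate}
These are equivalences of module categories over $\CC$. They carry
$\K_{X,\widetilde{M}_{\lambda}}$ to the homomorphism of free modules
$X\otimes\F_{\lambda}\to\mu X\otimes\F_{\lambda}$ defined by the canonical map
$(\mu X)^{*}\otimes X\to\F$.
\end{thm}
\pf
The objects $V\boxtimes M_{\lambda}$ are projective. Since $\lambda$ is dominant and
regular, every indecomposable projective object of $\OO_{\lambda}$ is a direct summand
of $E\otimes M_{\lambda}$ for some finite-dimensional $G^{g}$-module $E$ \cite{BG}. Such
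an $E$ is a summand of the restriction of a $G$-module. So every object is a quotient of
some $V\boxtimes M_{\lambda}$.

The functor $\iHom(M_{\lambda},\cdot)$ is therefore an exact and faithful module functor
(see Chapter 7 of \cite{EGNO}). By Theorem \ref{surj}, it sends $V\boxtimes M_{\lambda}$
to the free module $V\otimes\F_{\lambda}$ and is bijective on morphisms between these
objects. Hence it is an equivalence onto the finitely presented modules. All objects of
$\OO_{\lambda}$ have finite length, so finitely generated modules are finitely
presented.

If $\dim E_{\lambda}<\infty$, then $\iHom(M_{\lambda},\cdot)=\iHom(E_{\lambda},\cdot)$
on the semisimple category $\GG_{\lambda}^{[g]}$. Each object of this category is a
summand of some $V\boxtimes E_{\lambda}$. The same argument, with the second part of
Theorem \ref{surj}, proves the second statement. The last assertion restates the
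definition of the map $\F\to\iEnd(M_{\lambda})$.
\epfv

By (\ref{K1}) and naturality, the last assertion determines the monodromy on all
objects. For $\lambda=0$, the algebra $\F/I_{0}$ has the same isotypic multiplicities as
$\C[G/G^{g}]$. So $\GG_{0}^{[g]}$ can be viewed as the category of equivariant vector
bundles on a quantized twisted conjugacy class.

\section{Involutions and quantum symmetric pairs}

Let $\sigma$ be an involution of $\g$, placed in the position described by its Satake
diagram $(I_{\bullet},\tau)$, and let $\mu$ be the diagram automorphism in its outer
class. Let $B\subset U_{q}(\g)$ be the standard coideal subalgebra, as in \cite{Le},
\cite{Ko1} and \cite{DNTY1}. In the conventions of \cite{BK}, it is generated by the
$E_{j}$ and $F_{j}$ with $j\in I_{\bullet}$, the $K_{\beta}$ with $\beta\in P^{\sigma}$,
and the elements
$$B_{i}=F_{i}+\epsilon_{i}\,q^{(\alpha_{i},\sigma\alpha_{i}-2\rho_{\bullet})/2}\,
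T_{w_{\bullet}}(E_{\tau i})K_{i}^{-1}\qquad(i\notin I_{\bullet}).$$
The $\epsilon_{i}$ are roots of unity such that $B_{i}$ specializes to
$f_{i}+\sigma(f_{i})$ at $q=1$. We use the coproduct opposite to that of \cite{BK}, so
that $B$-modules form a left module category over $\CC$.

Put $v=e^{\pi i/\kappa m}$ for a sufficiently divisible integer $m$, so that all
structure constants are rational functions of $v$. We call a nonzero value of $v$ {\it
good} if it is not a root of unity. Apart from the statements about specialization, the
next proposition is due to Balagovi\'c and Kolb \cite{BK} and to Kolb \cite{Ko2}.

\begin{prop}\label{BK}
There are $B$-linear isomorphisms $\K_{X}:X\to\mu X$, natural in $X$ and rational in
$v$, with the following properties.
\begin{enumerate}
\item They satisfy {\rm(\ref{K2})} with $M$ the trivial $B$-module $\C$.
\item They are regular at $v=1$ and at every good $v$. At $v=1$ they are given by an
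element $k\in G$ with $\mu\Ad(k)=\sigma$.
\item At every good $v$, the operator $\K_{X,V}$ defined by {\rm(\ref{K1})} maps
$X\otimes U$ into $\mu X\otimes U$ for every $B$-submodule $U\subset V$. In particular,
it commutes with $B$-linear maps $V\to V'$.
\end{enumerate}
\end{prop}
\pf
The universal $K$-matrix of \cite{BK} is
$\mathfrak{X}\xi T_{w_{\bullet}}^{-1}T_{w_{0}}^{-1}$. Here $\xi$ acts on weight spaces
by monomials in $v$, and $\mathfrak{X}=1+\sum_{\beta>0}\mathfrak{X}_{\beta}$ with
$\mathfrak{X}_{\beta}\in U^{+}_{\beta}$. It gives $B$-linear maps $X\to\mu X$, and its
coproduct formula is (\ref{K2}) with both crossings of the same sign. Invert it if this
sign is negative, and divide it by $\theta_{X}$. This gives $\K_{X}$ and the first
property.

The series $\mathfrak{X}$ is uniquely determined by the equations
$B_{i}\mathfrak{X}=\mathfrak{X}\overline{B_{i}}$, where $B_{j}=F_{j}$ for
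$j\in I_{\bullet}$ and the bar is the bar involution of $U_{q}(\g)$. They express the
commutators $[F_{i},\mathfrak{X}_{\beta}]$ through components of lower weight. At $v=1$
and at good $v$, no nonzero element of $U^{+}_{\beta}$ with $\beta>0$ commutes with all
the $F_{i}$. By induction, each $\mathfrak{X}_{\beta}$ is regular at these points and
vanishes at $v=1$.

At $v=1$, equation (\ref{K2}) says that $\K$ is grouplike, so it is an element $k\in G$.
The automorphism $\mu\Ad(k)$ agrees with $\sigma$ on $\g^{\sigma}$ by $B$-linearity, and
on $\h$ by the formula above. These two subalgebras generate $\g$.

By \cite{Ko2}, over $\C(v)$ the matrix entries of $\K_{X,V}$ (or of its inverse, if we
have inverted) with respect to $X$ are given by elements of $B$. By Propositions 6.1 and
6.2 of \cite{Ko1}, a set of monomials in the $B_{i}$ is a basis of $U_{q}(\g)$ over its
nonnegative part, and a basis of $B$ over the subalgebra generated by its $E_{j}$ and
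$K_{\beta}$. One may use any set for which the corresponding monomials in the $F_{i}$
form a basis of $U^{-}$, and the transition between the two is unitriangular. Choose
monomials in the $F_{i}$ which remain a basis at the given good $v$. Then an element of
$B$ which is regular at $v$ specializes into the subalgebra generated by the specialized
generators. This proves the statement about submodules. For $B$-linear maps, apply it to
their graphs.
\epfv

The element $\mu k$ of $G\rtimes\langle\mu\rangle$ has finite order, so it is
$G$-conjugate to $s\mu$ for some $s\in T_{0}$ of finite order. From now on,
$g=\Ad(s)\mu$ is this conjugate of $\sigma$. Note that $\rho_{g}=\rho_{\kk}$.

By Propositions \ref{BK} and \ref{action}, there is a homomorphism from $\F$ to the
internal endomorphism algebra of the $B$-module $\C$. Let $I$ be its kernel and
$\chi:Z\to\C$ its restriction to $Z$. At every good $v$,
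\begin{equation}\label{bound}
\dim\Hom(V,\F/I)\le\dim V^{\kk}.
\end{equation}
Indeed, the left side is the rank of the map $\F[V]\to V^{*}$, whose image consists of
$B$-linear functionals. Over $\C(v)$, the space of such functionals has dimension at
most $\dim V^{\kk}$, by specialization to $v=1$. The rank of the map cannot increase
when $v$ is specialized to a good value.

\begin{prop}\label{chi}
At every good $v$, we have $\chi=\chi_{0}$.
\end{prop}
\pf
The values of both characters on $z_{\eta}$ are rational functions of $v$. So it is
enough to treat large $\kappa$ outside a countable set. At $v=1$, the character $\chi$
is evaluation at $s$. Near $v=1$, it is therefore evaluation at $se^{2\pi iy/\kappa}$,
where $y/\kappa\in\h_{0}$ is a convergent Puiseux series in $\kappa^{-1}$ without
constant term. A relation $(y,\beta)=a+\kappa b$ with $a\in\Q$ and $b\in\Q^{\times}$
cannot hold identically. So $y$ is nonresonant for $\kappa$ outside a countable set.

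After applying an element of $W_{\kk}$, we have $y=\lambda+\rho_{\kk}$ with $\lambda$
dominant. Then $\chi=\chi_{\lambda}$, and so $I\subset I_{\lambda}$. By Theorem
\ref{surj} and (\ref{bound}) with $V=\g$,
$$\dim\Hom_{\kk}(\g\otimes E_{\lambda},E_{\lambda})\le\dim\g^{\kk}.$$
The $\kk$-invariant functionals on $\g$ already give a subspace of this dimension. So
the map obtained by projecting $\g$ to $[\kk,\kk]$ and acting on $E_{\lambda}$ must be
$0$. Thus $\lambda$ belongs to the center $\mathfrak{z}$ of $\kk$. If $\mathfrak{z}=0$,
we are done.

Suppose that $\mathfrak{z}\ne0$. Then $\sigma$ is inner and $\mu=1$. A Chevalley
involution for a Cartan subalgebra contained in $\g^{\sigma}$ commutes with $\sigma$ and
acts as $-1$ on the center of $\g^{\sigma}$. The group $G^{\sigma}$ acts transitively on
the pairs of a Cartan and a Borel subalgebra which are in Satake position. So there is
an automorphism $\gamma$ with the same two properties which preserves $\h$ and
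$\mathfrak{b}$. It is the product of a symmetry of the Satake diagram and an element of
$\Ad(T)$, and hence it acts on $U_{q}(\g)$ as a Hopf algebra automorphism.

This automorphism permutes the $B_{i}$ up to scalars. Indeed, it multiplies their two
terms by constants independent of $v$, and these constants agree at $v=1$. It acts in
the same way on the $\overline{B_{i}}$, so it fixes $\mathfrak{X}$ by uniqueness. It
multiplies $\xi T_{w_{\bullet}}^{-1}T_{w_{0}}^{-1}$ by an element of $T$ independent of
$v$. This element is central, since both $k$ and $\gamma(k)$ induce $\sigma$. Hence
$\gamma(\K)=z\K$, where $z=\gamma(k)k^{-1}$ lies in the center of $G$. Taking quantum
traces, we see that $\gamma(t_{\lambda})$ is conjugate to $zt_{\lambda}$.

Now conjugate $k$ to $s$, and compose $\gamma$ with an element of $\Ad(G^{g})$ so that
it preserves $\h$ and $\mathfrak{b}\cap\kk$. Then $\gamma(s)=zs$,
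$\gamma(\rho_{\kk})=\rho_{\kk}$ and $\gamma(\lambda)=-\lambda$. So $t_{-\lambda}$ is
conjugate to $t_{\lambda}$. Both are close to $s$, so they are conjugate under the
stabilizer $W_{\kk}$ of $s$. This group fixes $\mathfrak{z}$, and therefore
$\lambda=0$.
\epfv

Let $\mathrm{Rep}\,B$ be the category of $B$-modules which are subquotients of
finite-dimensional $U_{q}(\g)$-modules of type $1$.

\begin{thm}\label{sym}
For every involution and every $\kappa\notin\Q$, there is an equivalence of module
categories over $\CC$
$$\Xi:\GG_{0}^{[g]}\to\mathrm{Rep}\,B$$
which sends $\widetilde{E}_{0}$ to the trivial module and carries the monodromy
{\rm(\ref{Kdef})} to the $K$-matrix.
\end{thm}
\pf
By Proposition \ref{chi} and Theorem \ref{surj}, we have $I\subset I_{0}$ and
$\dim\Hom(V,\F/I_{0})=\dim V^{\kk}$. With (\ref{bound}), this gives $I=I_{0}$. So
$\iEnd(E_{0})=\F/I_{0}$ embeds in the internal endomorphism algebra of the $B$-module
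$\C$. This embedding defines a faithful module functor $\Xi$ on the objects
$V\boxtimes E_{0}$, with $\Xi(V\boxtimes E_{0})=V|_{B}$. We extend it to their direct
summands, that is, to all of $\GG_{0}^{[g]}$. It matches $\K_{X,E_{0}}$ with $\K_{X}$ by
construction, and it matches the other operators $\K$ by (\ref{K1}).

Next we show that $\chi_{\lambda}\ne\chi_{0}$ when $E_{\lambda}$ is a nontrivial
irreducible $G^{g}$-module. If the two characters are equal, some $x\in G$ conjugates
$t_{\lambda}\mu$ to $t_{0}\mu$, because invariant functions separate closed classes.
Raise this relation to the order of $s\mu$. Since $\lambda$ is rational and $\kappa$ is
not, it follows that $x$ conjugates $\lambda+\rho_{\kk}$ to $\rho_{\kk}$. Then $x$
commutes with $s\mu$, so $x\in G^{g}$. Hence $\lambda+\rho_{\kk}\in W_{\kk}\rho_{\kk}$,
and $\lambda=0$.

We now prove that $\Xi$ is full. By duality, it is enough to consider a $B$-linear map
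$f:V\to\C$. By the third part of Proposition \ref{BK}, $f$ commutes with the action of
$Z$. By Proposition \ref{central} and the preceding paragraph, it vanishes on all
summands $\Xi(E_{\lambda})$ of $V$ with $\lambda\ne0$. The remaining summands are copies
of $\Xi(E_{0})=\C$. So $f$ is in the image of $\Xi$.

It remains to show that $\Xi(E)$ is irreducible when $E$ is. Let $U\subset\Xi(E)$ be a
$B$-submodule. By Theorem \ref{surj}, every morphism $V\boxtimes E\to V'\boxtimes E$ is
a sum of composites of morphisms of $\CC$ and operators $1\boxtimes\K_{X,E}$. By
Proposition \ref{BK}, its image under $\Xi$ maps $V\otimes U$ into $V'\otimes U$. Choose
$V$ and morphisms
$$E_{0}\stackrel{\iota}{\longrightarrow}V\boxtimes E\stackrel{p}{\longrightarrow}E_{0},
\qquad
E\stackrel{\iota'}{\longrightarrow}V^{*}\boxtimes E_{0}\stackrel{p'}{\longrightarrow}E$$
whose composites are identities. We use the same letters for their images under $\Xi$.
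The space $p(V\otimes U)$ is $0$ or $\C$.

If it is $0$, then
$$\iota'(U)=(1\otimes p)(1\otimes\iota)\iota'(U)\subset(1\otimes p)(V^{*}\otimes V\otimes U)=0,$$
and so $U=0$. If it is $\C$, then $\iota(\C)=\iota p(V\otimes U)\subset V\otimes U$, and
so
$$\Xi(E)=p'(1\otimes p)(V^{*}\otimes\iota(\C))\subset U.$$
Thus $\Xi(E)$ is irreducible. Every $V|_{B}$ is a direct sum of such modules, so each of
its subquotients is in the essential image of $\Xi$.
\epfv

The following consequences are immediate.

\begin{cor}
Let $q\in\C^{\times}$ not be a root of unity. Every finite-dimensional
$U_{q}(\g)$-module of type $1$ is completely reducible over $B$. The irreducible
$B$-modules which occur are in bijection with the irreducible $G^{\sigma}$-modules, and
$$[X\otimes\Xi(E):\Xi(E')]=\dim\Hom_{G^{\sigma}}(X\otimes E,E').$$
\end{cor}

\begin{cor}
Let $\kappa\notin\Q$, let $X$ be equipped with an isomorphism $\mu X\to X$, and let
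$E,E'$ be finite-dimensional $G^{g}$-modules. The monodromy representation of the braid
group of type $B_{n}$ on the solutions of {\rm(\ref{KZ})} with values in
$\Hom_{\kk}(X^{\otimes n}\otimes E,E')$ is equivalent to the representation on
$\Hom_{B}(X^{\otimes n}\otimes\Xi(E),\Xi(E'))$ given by the $R$-matrix and the
$K$-matrix.
\end{cor}

\end{document}
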